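\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathcal P}
\newcommand{\GG}{\mathcal G}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title[Lee--Yang zeros of the SK model]{The density of Lee--Yang zeros at the origin\\ in the Sherrington--Kirkpatrick model}
\author{Claude}
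\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the zeros of the Sherrington--Kirkpatrick partition function in a uniform complex magnetic field, at an arbitrary positive temperature. Letting the number of spins tend to infinity and then zooming in on zero field, we prove that the zeros become uniformly distributed in the plane. Their density per spin is $(q-\bar q)/2\pi$, where $q$ is the largest point of the support of the Parisi measure and $\bar q$ is its mean. The density is therefore positive exactly when replica symmetry is broken. The result follows from a second order expansion of the quenched free energy in a complex field.
\end{abstract}

\maketitle

\section{Introduction}

Lee and Yang \cite{LY} showed that the partition function of an Ising ferromagnet, as a function of a complex magnetic field, vanishes only on the imaginary axis. The linear density of its zeros at the origin is proportional to the spontaneous magnetisation. For a \textit{spin glass}, the zeros are not confined to a line. Numerical work \cite{ON} and cavity computations on the Bethe lattice \cite{MMNOS} indicate that they fill two-dimensional regions, and that their planar density reaches the real axis at the spin glass transition.

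This raises the question of what replaces the Lee--Yang formula in a spin glass. We answer it for the \textit{Sherrington--Kirkpatrick} (SK) \textit{model} by computing the planar density of zeros at the origin, at every positive temperature. The answer bears on two matters.

\begin{enumerate}
\item \textbf{Replica symmetry breaking.} The density is an explicit functional of the Parisi measure which vanishes only for point masses. Hence the spin glass phase can be recognised from the zeros alone.

\item \textbf{Interference.} In an imaginary field, the terms of the partition function cancel at an exponential rate. We find that, to second order in the field, this rate is given by the susceptibility of a single pure state. The response to a real field is given by the equilibrium susceptibility. The zeros account for the difference between the two.
\end{enumerate}

\subsection{The SK model in a complex field}

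Let $(J_{ij})$ be independent standard Gaussian variables and let $\beta>0$. For $\sigma\in\Sigma_N:=\{-1,1\}^N$, set
\[
H_N(\sigma):=\frac{\beta}{\sqrt{2N}}\sum_{i,j=1}^N J_{ij}\sigma_i\sigma_j,
\qquad M(\sigma):=\sum_{i=1}^N\sigma_i .
\]
The partition function in the field $h\in\C$ is
\begin{equation}
Z_N(h):=\sum_{\sigma\in\Sigma_N}e^{H_N(\sigma)+hM(\sigma)} .
\end{equation}
Its zeros, always counted with multiplicity, are the \textit{Lee--Yang zeros}. They are $i\pi$-periodic, and there are $N$ of them in each period strip.

\subsection{The Parisi measure}

For a probability measure $\alpha$ on $[0,1]$, write $\alpha(t):=\alpha([0,t])$. Given $b>0$, let $\Phi_{\alpha,b}$ solve
\[
\partial_t\Phi+\frac{b^2}{2}\big(\partial_y^2\Phi+\alpha(t)(\partial_y\Phi)^2\big)=0,
\qquad \Phi(1,y)=\log\cosh y,
\]
and put
\[
\PP(\alpha;b,x):=\log2+\Phi_{\alpha,b}(0,x)-\frac{b^2}{2}\int_0^1t\alpha(t)\,\dd t .
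\]
The Parisi formula \cite{Gu,Ta1} states that $N^{-1}\E\log Z_N(x)\to\min_\alpha\PP(\alpha;\beta,x)$ for real $x$. The minimiser is unique \cite{AC2}. We denote the minimiser for $x=0$ by $\mu$, and define
\begin{equation}
P:=\PP(\mu;\beta,0),\qquad q:=\max\supp\mu,\qquad \bar q:=\int t\,\mu(\dd t).
\end{equation}
Thus $q$ is the Edwards--Anderson parameter. The numbers
\[
\chi_1:=1-\bar q,\qquad \chi_0:=1-q
\]
are, up to a factor $\beta$, the field-cooled and zero-field-cooled susceptibilities of the physics literature \cite{MPV}. Finally, let
\begin{equation}
Q(x+iy):=\tfrac12\chi_1x^2-\tfrac12\chi_0y^2 .
\end{equation}

\subsection{Notation}

For $u,v\in\R^N$, we write $R(u,v):=u\cdot v/N$ and $\|u\|^2:=R(u,u)$. The symbol $\Av_\e$ denotes the average with respect to area over the square
\[
S_\e:=\{x+iy\colon |x|,|y|\le\e\}.
\]
Positive constants $c,C$ depend only on $\beta$. The parameter $\e$ is smaller than a constant $\e_0(\beta)$ and is held fixed as $N\to\infty$. An event holds \textit{with high probability} (w.h.p.) if its probability tends to one in this limit.

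\subsection{Main results}

\begin{theorem}[Density of zeros]\label{thm:zeros}
Let $\beta>0$, and let $\mathcal N_N(\e)$ be the number of zeros of $Z_N$ in the disc $|h|\le\e$. For $0<\e\le\e_0(\beta)$,
\begin{equation}\label{eq:count}
\limsup_{N\to\infty}\E\left|\frac{\mathcal N_N(\e)}{N\pi\e^2}-\frac{q-\bar q}{2\pi}\right|\le C\e^{1/450}.
\end{equation}
Moreover, for every $C^2$ function $f$ supported in the interior of $S_1$,
\begin{equation}\label{eq:equi}
\limsup_{N\to\infty}\E\left|\frac1{N\e^2}\sum_{h\colon Z_N(h)=0}f(h/\e)-\frac{q-\bar q}{2\pi}\int_\C f\right|
\le C\|\Delta f\|_\infty\,\e^{1/150}.
\end{equation}
\end{theorem}

The proof is in Section~\ref{sec:zeros}.

\begin{remark}
The measure $\mu$ is a point mass if and only if $\beta\le1$, see \cite[Remark~2]{Ch}. So the density is positive if and only if $\beta>1$. In that case, every neighbourhood of the origin contains order $N$ zeros. Lopatto \cite{Lo} has shown that $\supp\mu=[0,q]$ for $\beta>1$. By \eqref{eq:Gamma}--\eqref{eq:chi} below, this gives $\chi_1=1/\beta$, and the density becomes
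\[
\frac1{2\pi}\Big(q-1+\frac1\beta\Big).
\]
Our proofs do not use \cite{Lo}.
\end{remark}

Theorem~\ref{thm:zeros} is a consequence of the following expansion.

\begin{theorem}[Free energy in a complex field]\label{thm:free}
For $\beta>0$ and $0<\e\le\e_0(\beta)$,
\begin{equation}
\limsup_{N\to\infty}\E\Av_\e\left|\frac1N\log|Z_N(h)|-P-Q(h)\right|\le C\e^{2+1/150}.
\end{equation}
\end{theorem}

The proof is in Section~\ref{sec:free}.

\begin{remark}
The error exponents are not optimised. We do not claim that the distribution of zeros converges at a fixed scale $\e$; the estimates constrain all of its limit points.
\end{remark}

\begin{remark}
In physics, zeros of mean-field spin glasses have been computed for the random energy model \cite{MP} and by the replica method \cite{Tak,OT}. The rigorous work that we know concerns complex temperature. The zeros have been determined for the random energy model \cite{KK} and the spherical SK model \cite{SSK}, and zero-free regions at high temperature are known for mixed $p$-spin models \cite{BHLLR,Static}. To our knowledge, Theorem~\ref{thm:zeros} is the first rigorous computation of a density of zeros for the Ising SK model in its spin glass phase.
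\end{remark}

\subsection{A coupled partition function}

The main object in the proofs is the entire function
\begin{equation}\label{eq:Pi}
\Pi(z_1,z_2,w):=\sum_{\sigma,\tau\in\Sigma_N}
e^{H_N(\sigma)+H_N(\tau)+z_1M(\sigma)+z_2M(\tau)+w\,\sigma\cdot\tau}.
\end{equation}
We have $\Pi(h,\bar h,0)=|Z_N(h)|^2$. For $w>0$, the quantity $e^{Nw}\Pi(h,\bar h,w)$ is the conditional second moment of $Z_N(h)$ after a Gaussian field of variance $w$ has been added.

We first bound $\log|\Pi|$ from above by a pluriharmonic function which is almost attained at a real point. By subharmonicity, the bound is then almost attained at most complex points. This determines the conditional second moment. We then show that the second moment gives the typical size of the partition function. The Gaussian field needed for this step is found inside the model, by tying a small fraction of the spins together.

\subsection{Organization of the paper}

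Section~\ref{sec:real} treats $\Pi$ at real parameters. In Section~\ref{sec:complex}, a moment computation inside pure states gives the upper bound at complex parameters. Section~\ref{sec:second} determines the second moment and compares it with typical values. Sections~\ref{sec:free} and~\ref{sec:zeros} complete the proofs of the two theorems.

\section{Proof of the estimates at real parameters}\label{sec:real}

We fix the abbreviations
\begin{equation}
n:=N\e^2,\quad \omega:=\e^{1/49},\quad \kappa:=\omega^{1/3},\quad
K:=3+8\beta^2,\quad w_0:=4\beta^2\e^2 .
\end{equation}
In Sections~\ref{sec:real}--\ref{sec:second}, we allow $H_N$ to be taken at an inverse temperature $\beta_N$ with
\begin{equation}\label{eq:b}
\beta_N\to b,\qquad |b-\beta|\le\e^2 .
\end{equation}
The quantities $\mu,q,\chi_0,\chi_1,P$ always refer to $\beta$, and we set $P':=\PP(\mu;b,0)$. The Gibbs measure of $H_N$ in zero field is denoted by $\nu$.

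\subsection{Known facts}

Write $\Phi:=\Phi_{\mu,\beta}$, with primes for derivatives in $y$. Let $W$ be a standard Brownian motion and let
\[
\dd X_t=\beta^2\mu(t)\Phi'(t,X_t)\,\dd t+\beta\,\dd W_t,\qquad X_0=0 .
\]
Put $u_t:=\Phi'(t,X_t)$, $\Gamma(t):=\E u_t^2$ and $\chi(t):=\E\Phi''(t,X_t)$.

By \cite[Propositions~2 and~3]{AC1}, the function $\Phi(t,\cdot)$ is even, with $|\Phi'|\le1$ and $0<\Phi''\le1$. By It\^o's formula, $u$ is a martingale, and
\begin{equation}\label{eq:Gamma}
\Gamma'(t)=\beta^2\E\Phi''(t,X_t)^2,\qquad
\Gamma'(t)-\Gamma'(0)=\int_0^t\big(\gamma_1(s)-\mu(s)\gamma_2(s)\big)\,\dd s
\end{equation}
with continuous $\gamma_1,\gamma_2$. The optimality of $\mu$ gives
\begin{equation}\label{eq:opt}
\Gamma(t)=t,\ \ \Gamma'(t)\le1\ \text{ on }\supp\mu,\qquad
\int_0^1(\alpha(t)-\mu(t))(\Gamma(t)-t)\,\dd t\ge0
\end{equation}
for all $\alpha$, see \cite[Theorem~5]{AC1} and \cite[Theorem~2]{Ch}. It\^o's formula also yields $\chi'(t)=-\mu(t)\Gamma'(t)\in[-\beta^2,0]$. Since $\chi(1)=1-\Gamma(1)$, it follows that
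\begin{equation}\label{eq:chi}
\chi(q)=1-\Gamma(q)=\chi_0,\qquad \chi(0)=1-\int\Gamma\,\dd\mu=\chi_1 .
\end{equation}

Next we recall the Guerra--Talagrand bound \cite[Section~15.7]{Ta2}, in the form given in \cite[Section~2.2]{Ch}. For $u\in[0,1]$, let $\mu_u(t):=\mu(t)/2$ if $t<u$ and $\mu_u(t):=\mu(t)$ otherwise. Let $T(t)$ be the $2\times2$ matrix with diagonal entries $b^2$ and off-diagonal entries $b^2\mathbf 1_{\{t<u\}}$. Let $\Psi$ solve
\begin{gather*}
\partial_t\Psi+\tfrac12\operatorname{tr}(T\nabla^2\Psi)+\tfrac12\mu_u(t)\,\nabla\Psi\cdot T\nabla\Psi=0,\\
\Psi(1,y_1,y_2)=\log(\cosh y_1\cosh y_2\cosh\lambda+\sinh y_1\sinh y_2\sinh\lambda).
\end{gather*}
At inverse temperature $b$, and for an attainable overlap $u\in[-1,1]$, define
\[
F_N(u;x_1,x_2):=\frac1N\E\log\sum_{R(\sigma,\tau)=u}e^{H_N(\sigma)+H_N(\tau)+x_1M(\sigma)+x_2M(\tau)} .
\]
The bound states that, for $u\ge0$ and all real $\lambda,x_1,x_2$,
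\begin{equation}\label{eq:GT}
F_N(u;x_1,x_2)\le\GG:=2\log2+\Psi(0,x_1,x_2)-\lambda u-b^2\int_0^1t\mu(t)\,\dd t .
\end{equation}

We also use two standard regularity properties. First, $\PP$ and $\Psi$ are Lipschitz in the measure for the distance $d(\alpha,\alpha'):=\int_0^1|\alpha(t)-\alpha'(t)|\,\dd t$, see \cite{Gu,Ch}. Second, for bounded $b$, each partial derivative of positive order of $\PP$ or $\GG$ in $b$, $\lambda$ and the fields is bounded, uniformly in the measure and in $u$. Indeed, for finitely supported measures, $\Phi_{\alpha,b}$ and $\Psi$ are free energies of one or two spins coupled to a Ruelle cascade \cite{Pa2}. After Gaussian integration by parts, their derivatives are Gibbs averages of bounded functions. These bounds pass to uniform limits.

\subsection{Properties of the Parisi measure}

Part (ii) of the next lemma is contained in \cite{Lo} for $\beta>1$. We include a short proof.

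\begin{lemma}\label{lem:parisi}
The following statements hold.
\begin{itemize}
\item[(i)] $t-\Gamma(t)\ge c(t-q)^2$ for $t\in[q,1]$.
\item[(ii)] $\mu(\{q\})>0$.
\item[(iii)] $d(\alpha,\mu)\le C\big(\PP(\alpha;\beta,0)-P\big)^{1/12}$ for every $\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $t\ge q$, we have $\Phi(t,y)=\log\cosh y+\beta^2(1-t)/2$. Let $B:=\beta W$ and $V:=\exp(-\int\Phi(s,B_s)\,\mu(\dd s))$. By Girsanov's theorem, the law of $X$ on $[0,t]$ has density $Ve^{\Phi(t,B_t)}$ with respect to that of $B$. Hence
\[
\Gamma'(t)=\beta^2e^{\beta^2(1-t)/2}\,\E\,\psi(B_t-B_q),\qquad
\psi(y):=\E\big[V\sech^3(B_q+y)\big].
\]
Now $V$ is an even log-concave functional of the path. By Pr\'ekopa's theorem, $\psi$ is even and log-concave, and so it is non-increasing in $|y|$. Therefore
\begin{equation}\label{eq:decay}
\Gamma'(t)\le e^{-\beta^2(t-q)/2}\,\Gamma'(q),\qquad t\ge q .
\end{equation}
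Together with $\Gamma(q)=q$ and $\Gamma'(q)\le1$, this proves (i).

(ii) We have $q<1$ because $\Gamma(1)<1$. By \eqref{eq:Gamma} and \eqref{eq:decay}, $\gamma_1(q)-\gamma_2(q)<0$. Suppose that $\mu(\{q\})=0$. Then $t\mapsto\mu(t)$ is continuous at $q$, so $\Gamma$ is strictly concave near $q$. The equation $\Gamma(t)=t$ has at most two solutions there. Thus $q$ is isolated in $\supp\mu$, and is an atom after all.

(iii) By \cite[Theorem~3]{AC2}, $\Phi_{\alpha,\beta}(0,0)$ is the maximum of
\[
\E\Big[\log\cosh\Big(\beta^2\int_0^1\alpha(t)v_t\,\dd t+\beta W_1\Big)-\frac{\beta^2}2\int_0^1\alpha(t)v_t^2\,\dd t\Big]
\]
over progressively measurable $v$ with $|v|\le1$. For $\alpha=\mu$, the maximum is attained at $v=u$. Put $f(t):=\alpha(t)-\mu(t)$ and $I:=\beta^2\int_0^1f(t)u_t\,\dd t$. As $|I|\le\beta^2$,
\[
\log\cosh(X_1+I)\ge\log\cosh X_1+u_1I+cI^2\sech^2X_1 .
\]
Taking $v=u$ for the measure $\alpha$, and using $\E u_1u_t=\Gamma(t)$, we get
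\[
\mathcal D:=\PP(\alpha;\beta,0)-P\ge\frac{\beta^2}2\int_0^1f(t)(\Gamma(t)-t)\,\dd t+c\,\E[I^2\sech^2X_1].
\]
The integral is non-negative by \eqref{eq:opt}. The Cauchy--Schwarz inequality gives
\[
(\E I^2)^2\le\E[I^2\sech^2X_1]\,\E[I^2\cosh^2X_1]\le C\mathcal D .
\]
Let $F(t):=\int_t^1f$. Then $I=\beta^2\int_0^1F\,\dd u$, so $\E I^2=\beta^4\int F^2\Gamma'\ge c\int F^2$. Since $F$ is $1$-Lipschitz and $F(1)=0$, we have $\|F\|_\infty^3\le3\int F^2\le C\mathcal D^{1/2}$. Finally,
\[
d(\alpha,\mu)^2\le\int_0^1f^2=\int F\,\dd(\alpha-\mu)\le2\|F\|_\infty\le C\mathcal D^{1/6}.\qedhere
\]
\end{proof}

\subsection{Two coupled replicas}

\begin{proposition}\label{prop:real}
Fix $\delta\ge\e^{1/3}$. The following statements hold w.h.p.
\begin{itemize}
\item[(i)] For all real $|x|\le\e$, $|\theta|\le2\e$ and $\beta^2\theta^2\le w\le K\e^2$,
\[
\log\Pi(x+\theta,x-\theta,w)\le N(2P'+\chi_1x^2+\chi_0\theta^2+qw)+C\omega n .
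\]
\item[(ii)] For all real $|x|\le\e$,
\[
\log\Pi(x,x,w_0)\ge N(2P'+\chi_1x^2+qw_0)-C\omega n .
\]
\item[(iii)] $\nu^{\otimes2}\{R(\sigma,\tau)\ge q+\delta\}\le e^{-c\delta^4N}$.
\end{itemize}
\end{proposition}

\begin{proof}
The free energies involved, including those with a prescribed overlap, satisfy Gaussian concentration. They are uniformly Lipschitz in the fields and in $w$, and the overlap takes $N+1$ values. It therefore suffices to estimate their expectations at fixed parameters. These are Lipschitz in the inverse temperature, so we may take $\beta_N=b$.

\textit{Upper bounds.} We expand $\GG$, with $x_1=x+\theta$ and $x_2=x-\theta$, around $b=\beta$ and $\lambda=x=\theta=0$. For $b=\beta$, $\lambda=0$ and $t\ge u$,
\[
\Psi=\Phi(t,y_1)+\Phi(t,y_2),\qquad \partial_\lambda\Psi=\Phi'(t,y_1)\Phi'(t,y_2).
\]
For $t<u$, the equation contains only derivatives in the direction $(1,1)$. On the diagonal, $\Psi(t,y,y)=2\Phi(t,y)$, and the linearised equation is the backward equation of $X$. The first derivative of $\Psi(t,y+\theta,y-\theta)$ in $\theta$ vanishes at $\theta=0$. Hence both $\partial_\lambda\Psi$ and $\partial_\theta^2\Psi$ solve this backward equation. At the base point we obtain
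\begin{equation}\label{eq:derivs}
\GG=2P,\quad \partial_\lambda\GG=\Gamma(u)-u,\quad
\partial_x^2\GG=2\chi_1,\quad \partial_\theta^2\GG=2\chi(u).
\end{equation}

For $\lambda=0$, the function $\GG$ is even in $x$ and in $\theta$, and it equals $2P'$ at $x=\theta=0$. Taylor's formula and \eqref{eq:GT} give
\[
F_N(u;x+\theta,x-\theta)\le2P'+\chi_1x^2+\chi(u)\theta^2+C\e^4,\qquad u\ge0 .
\]
For $u<0$, the substitution $\tau\to-\tau$ replaces $u$ by $-u$ and exchanges $x$ and $\theta$. This gives the bound $2P'+\chi_1(x^2+\theta^2)+C\e^4$. As $\chi$ is non-increasing and $\beta^2$-Lipschitz, we have for all $u$
\begin{equation}\label{eq:small}
F_N(u;x+\theta,x-\theta)\le2P'+\chi_1x^2+\chi_0\theta^2+\beta^2\theta^2(q-u)_+ +C\e^4 .
\end{equation}

For $u\ge q$, take $\lambda$ to be a small constant multiple of $u-\Gamma(u)$. The function $\GG$ is invariant under $(x_1,x_2)\to(-x_1,-x_2)$, so the fields and the change of temperature contribute $O(\e^2)$. By \eqref{eq:derivs} and Lemma~\ref{lem:parisi}(i),
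\begin{equation}\label{eq:large}
F_N(u;x+\theta,x-\theta)\le2P-c(u-q)^4+C\e^2 .
\end{equation}
The limiting free energy at $(b,0)$ is at least $P-C\e^2$, so \eqref{eq:large} proves (iii). To prove (i), add $wu$ and use \eqref{eq:large} for $u\ge q+\e^{1/3}$. For the remaining $u$, use \eqref{eq:small} and
\[
wu+\beta^2\theta^2(q-u)_+\le w(q+\e^{1/3}).
\]

\textit{Lower bound.} Let $\langle\cdot\rangle$ denote the average over two independent samples from the Gibbs measure in the field $x$, and let $R$ be their overlap. All moments $\langle R^k\rangle$ are non-negative. Hence
\begin{equation}\label{eq:abs}
\Pi(x,x,w_0)=Z_N(x)^2\langle e^{w_0NR}\rangle\ge\tfrac12Z_N(x)^2\langle e^{w_0N|R|}\rangle .
\end{equation}
We treat the two factors in turn.

Uniformly in $\alpha$, we have $|\PP(\alpha;b,x)-\PP(\alpha;\beta,0)|\le C\e^2$. By Lemma~\ref{lem:parisi}(iii), there is $d_*=C\e^{1/6}$ such that
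\begin{equation}\label{eq:near}
\PP(\alpha;b,x)\le\min\PP(\cdot\,;b,x)+\e^2\quad\Longrightarrow\quad d(\alpha,\mu)\le d_* .
\end{equation}
Let $\alpha$ be the minimiser at $(b,x)$ and let $E:=\PP(\alpha;\cdot,\cdot)-\PP(\mu;\cdot,\cdot)$. Near $(\beta,0)$, the function $E$ is $O(d_*)$ and has bounded derivatives. Finite differences with steps $d_*^{1/2}$ and $d_*^{1/4}$ show that $\partial_bE$ and $\partial_x^2E$ are $O(d_*^{1/2})$. Moreover, $E$ is even in $x$ and $E(\beta,0)\ge0$. Thus $E(b,x)\ge-C\e^{2+1/12}$, and the Parisi formula gives
\begin{equation}\label{eq:realfree}
\lim_{N\to\infty}\frac1N\E\log Z_N(x)\ge P'+\tfrac12\chi_1x^2-C\e^{2+1/12}.
\end{equation}

Put $a:=\mu(\{q\})>0$, $q_1:=q-3d_*/a$ and $q_2:=q-4d_*/a$. In view of \eqref{eq:abs} and \eqref{eq:realfree}, it remains to show that
\begin{equation}\label{eq:reach}
\liminf_{N\to\infty}\frac1N\E\log\langle e^{w_0N|R|}\rangle\ge w_0q_2 .
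\end{equation}
This is trivial if $q_2\le0$. Otherwise, choose an even $p\ge4$ with $\frac a2q_1^p\ge2q_2^p$. Add to the Hamiltonian an independent Gaussian field with covariance $sNR^p$, where $s>0$ is small. This changes the left side of \eqref{eq:reach} by $O(s)$. It changes the Parisi functional by $O_p(s)$, uniformly in the measure. So, by \eqref{eq:near}, the new Parisi measure $\alpha_s$ satisfies $d(\alpha_s,\mu)\le d_*$ for small $s$. As $\mu(t)\le1-a$ for $t<q$, this forces $\alpha_s((q_1,1])\ge a/2$.

When a $p$-spin term is present, $\E\langle R^p\rangle$ converges to the $p$-th moment of the Parisi measure \cite{Pa1}. In the perturbed model, therefore,
\[
\liminf_{N\to\infty}\E\langle\mathbf 1_{\{|R|\ge q_2\}}\rangle\ge\tfrac a2q_1^p-q_2^p>0 .
\]
Thus $\log\langle e^{w_0N|R|}\rangle\ge w_0Nq_2-O(1)$ with probability bounded away from zero. By concentration, \eqref{eq:reach} holds in the perturbed model. Letting $s\downarrow0$ completes the proof.
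\end{proof}

\section{Proof of the upper bound at complex parameters}\label{sec:complex}

Let $\D_K$ be the polydisc $\{|z_1|,|z_2|\le K\e,\ |w|\le K\e^2\}$. For a point $\mathbf z=(z_1,z_2,w)$, write $y_1:=\Im z_1$ and $y_2:=\Im z_2$.

\begin{proposition}[Cancellation]\label{prop:cancel}
W.h.p., for all $\mathbf z\in\D_K$,
\begin{equation}\label{eq:cancel}
|\Pi(\mathbf z)|\le\Pi(\Re\mathbf z)\exp\Big(-\frac N2\chi_0(y_1^2+y_2^2)+C\omega n\Big).
\end{equation}
\end{proposition}

We split $\nu$ into pieces on which linear functions concentrate, and compute high moments on each piece. Decompositions into concentrated pieces appear in the work of Austin \cite{Au}, and states of this kind underlie the TAP analysis of \cite{CPS}. High moments of a constrained complex partition function were used for branching Brownian motion by Hartung and Klimovsky \cite{HK}.

\subsection{Decomposition into pure states}

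\begin{lemma}\label{lem:states}
Let $\nu$ be any probability measure on $\Sigma_N$, let $0<\rho<1$, and let $s$ satisfy $e^{-s}\le\rho^2/2$. There are disjoint sets $A_j$ and points $m_j\in[-1,1]^N$ with the following properties. The complement of $\bigcup_jA_j$ has measure at most $e^{-s}$, and $\nu(A_j)\ge e^{-4s/\rho^2}$. The measures $\nu_j:=\nu(\cdot\mid A_j)$ satisfy
\begin{equation}\label{eq:pure}
\nu_j\{|R(v,\sigma-m_j)|>2\rho\|v\|\}\le2e^{-s}\qquad\text{for all }v\in\R^N .
\end{equation}
\end{lemma}

\begin{proof}
We remove sets one at a time. Suppose that the remaining set $U$ has measure greater than $e^{-s}$. For $B\subset U$ of positive measure, let $m_B$ be the barycentre of $\nu(\cdot\mid B)$. Choose $B$ to maximise
\[
\log\nu(B)+2s\rho^{-2}\|m_B\|^2 .
\]
Comparison with $U$ gives $\nu(B)\ge e^{-s-2s/\rho^2}$. Put $m:=m_B$ and
\[
A:=\{\sigma\in B\colon R(\sigma-m,m)\ge-\rho^2\}.
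\]
The variable $R(\sigma-m,m)$ is at most $1$ and has mean zero on $B$. Hence
\[
\nu(A)\ge\tfrac12\rho^2\nu(B)\ge e^{-s}\nu(B)\ge e^{-4s/\rho^2}.
\]
If $B'\subset A$ and $\nu(B')\ge e^{-s}\nu(A)$, then maximality gives $\|m_{B'}\|^2\le\|m\|^2+\rho^2$. Consequently,
\[
\|m_{B'}-m\|^2=\|m_{B'}\|^2-\|m\|^2-2R(m_{B'}-m,m)\le3\rho^2 .
\]
The set $\{\sigma\in A\colon R(v,\sigma-m)>2\rho\|v\|\}$ must therefore have measure less than $e^{-s}\nu(A)$. The same holds for $-v$, which proves \eqref{eq:pure}. Remove $A$ and repeat.
\end{proof}

Let $\eta$ be uniform on $\Sigma_N$ and independent of $H_N$. For each fixed $\eta$, the map $\sigma_i\mapsto\eta_i\sigma_i$ preserves the overlaps and the law of $H_N$. So the law of the random function $\Pi$ is unchanged if we replace $M(\sigma)$ by $\eta\cdot\sigma$. We do so for the rest of this section. Set
\[
k:=\lceil\e^{-1/7}\rceil,\qquad \delta:=1/k,\qquad \rho:=\delta^2,\qquad s:=k^3n .
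\]
We condition on a Hamiltonian satisfying Proposition~\ref{prop:real}(iii), and apply Lemma~\ref{lem:states} to $\nu$. The resulting sets do not depend on $\eta$.

Put $q_j:=\|m_j\|^2$. By \eqref{eq:pure}, two independent samples from $\nu_j$ have overlap at least $q_j-4\rho$ with probability at least $1/2$. Thus
\[
\nu^{\otimes2}\{R\ge q_j-4\rho\}\ge\tfrac12e^{-8k^7\e^2N}.
\]
Here $k^7\e^2$ is of order $\e$, whereas $\delta^4$ is of order $\e^{4/7}$. Proposition~\ref{prop:real}(iii) therefore implies $q_j\le q+\delta+4\rho$, and so
\begin{equation}\label{eq:qj}
1-q_j\ge\chi_0-2\delta\qquad\text{for all }j .
\end{equation}

\subsection{Moment computation in a pair of states}

Fix $j$ and $l$, and define
\begin{align*}
L(\mathbf z)&:=\iint e^{z_1\eta\cdot\sigma+z_2\eta\cdot\tau+w\,\sigma\cdot\tau}\,\nu_j(\dd\sigma)\nu_l(\dd\tau),\\
Y(\mathbf z)&:=L(\mathbf z)\,e^{-z_1\eta\cdot m_j-z_2\eta\cdot m_l-w\,m_j\cdot m_l},\\
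G(\mathbf z)&:=Y(\mathbf z)\,e^{-\frac N2((1-q_j)z_1^2+(1-q_l)z_2^2)} .
\end{align*}

\begin{lemma}\label{lem:moments}
For large $N$, uniformly in $j$ and $l$, we have $\E_\eta\sup_{\D_{2K}}|G|^{2k}\le e^{C_1n}$.
\end{lemma}

\begin{proof}
By the sub-mean value inequality, it suffices to bound $\E_\eta|G(\mathbf z)|^{2k}$ for fixed $\mathbf z\in\D_{3K}$. Write $Y^k\overline Y^k$ as an integral over $2k$ independent pairs $(\sigma,\tau)$. Let $d_1,\dots,d_{4k}$ be the corresponding vectors $\sigma-m_j$ and $\tau-m_l$. The part of the exponent that depends on $\eta$ is $\eta\cdot v$, where $v=\sum_r\zeta_rd_r$ and each of $z_1,\bar z_1,z_2,\bar z_2$ occurs $k$ times among the $\zeta_r$. Its expectation gives the factor $\prod_i\cosh v_i$, and $|v_i|\le Ck\e\le1$. Thus
\[
\log\Big|\prod_i\cosh v_i\Big|\le\frac12\Re\sum_iv_i^2+Ck^4\e^4N
\le\frac N2\Re\sum_{r,r'}\zeta_r\zeta_{r'}R(d_r,d_{r'})+Cn .
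\]

We have $\|\sigma-m_j\|^2=1-q_j-2R(m_j,\sigma-m_j)$, and similarly for $\tau$. By \eqref{eq:pure} and independence, the following estimates hold outside a set of measure $Ck^2e^{-s}$:
\begin{itemize}
\item $|R(d_r,d_{r'})|\le4\rho$ for $r\ne r'$;
\item $\|d_r\|^2$ is within $4\rho$ of $1-q_j$ or $1-q_l$, according to the type of $d_r$;
\item $|R(\sigma,\tau)-R(m_j,m_l)|\le4\rho$ for each of the $2k$ pairs.
\end{itemize}
When they hold, the main part of the terms $r=r'$ cancels the normalisation in $G$. All other terms, including those containing $w$, contribute at most $Ck^2\rho n=Cn$ to the exponent. On the exceptional set, the exponent is at most $Ck^2n$. Hence
\[
\E_\eta|G(\mathbf z)|^{2k}\le e^{Cn}+Ck^2e^{-k^3n+Ck^2n}.
\]
This proves the lemma, since $k$ is large when $\e$ is small.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cancel}}

\begin{proof}
Call the pair $(j,l)$ \textit{good} if $\sup_{\D_{2K}}|G|\le e^{C_2\delta n}$, where $C_2$ is a large constant. By Lemma~\ref{lem:moments}, a given pair fails to be good with probability at most $e^{(C_1-2C_2)n}$.

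\textit{The remainder.} The ratio $\Pi(\mathbf z)/Z_N(0)^2$ is an integral with respect to $\nu^{\otimes2}$. On $\D_K$, its integrand is bounded by
\[
\exp\big(K\e|\eta\cdot\sigma|+K\e|\eta\cdot\tau|+Kn\big),
\]
whose second moment in $\eta$ is at most $e^{Cn}$. Consider the integral of this bound over the complement of the union of the good sets $A_j\times A_l$. By the Cauchy--Schwarz inequality, its expectation is at most
\[
e^{Cn}\big(2e^{-s}+e^{(C_1/2-C_2)n}\big)\le e^{-2K^2n}
\]
if $C_2$ is large enough. So w.h.p.\ it is at most $e^{-K^2n}$. Since $\nu$ is symmetric under $\sigma\to-\sigma$, Jensen's inequality gives $\Pi(\Re\mathbf z)\ge Z_N(0)^2$. Also $\frac N2\chi_0(y_1^2+y_2^2)\le K^2n$. The contribution of the remainder thus satisfies \eqref{eq:cancel}.

\textit{A good pair.} We use the rescaled coordinates $(z_1/\e,z_2/\e,w/\e^2)$ to measure distances. The function
\[
U:=C_2\delta-n^{-1}\log|G|
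\]
is non-negative on $\D_{2K}$. Since $G(0)=1$, its average over $\D_{2K}$ is at most $C_2\delta$. Let $\mathbf x\in\D_K$ be real and put $r:=\delta^{1/7}\le\omega$. The ball of radius $r$ around $\mathbf x$ in $\C^3$ contains a point $\mathbf z'$ with $U(\mathbf z')\le C\delta r^{-6}=Cr$.

Now $Y$ is the Laplace transform of a probability measure, so $Y(\Re\mathbf z')\ge|Y(\mathbf z')|$. On the real points of $\D_{2K}$, the function $n^{-1}\log Y$ is convex, vanishes at the origin and is bounded above by $C$. It is therefore $C$-Lipschitz on the real points of $\D_{3K/2}$. Moving from $\Re\mathbf z'$ to $\mathbf x$, we conclude that
\[
G(\mathbf x)\ge e^{-Crn}.
\]
Together with \eqref{eq:qj}, this gives, for all $\mathbf z\in\D_K$,
\[
\frac{|L(\mathbf z)|}{L(\Re\mathbf z)}
=\frac{|G(\mathbf z)|}{G(\Re\mathbf z)}\,e^{-\frac N2((1-q_j)y_1^2+(1-q_l)y_2^2)}
\le e^{-\frac N2\chi_0(y_1^2+y_2^2)+C\omega n}.
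\]
Summing over the good pairs with weights $\nu(A_j)\nu(A_l)$ completes the proof.
\end{proof}

\section{Second moments and typical values}\label{sec:second}

We need the following form of Cartan's classical estimate.

\begin{lemma}\label{lem:cartan}
Let $f$ be holomorphic in the unit disc, with $|f|\le1$ and $f(0)\ne0$. For every segment $I\subset\{|z|\le1/2\}$ of length $\ell$,
\[
\frac1\ell\int_I\log\frac1{|f|}\le C\log\frac2\ell\cdot\log\frac1{|f(0)|}.
\]
\end{lemma}

\begin{proof}
By the Blaschke factorisation, $\log(1/|f|)$ is the sum of a non-negative harmonic function and the Green functions $\log|(1-\bar az)/(z-a)|$ of the zeros $a$. It suffices to prove the estimate for each term. Harnack's inequality handles the harmonic term and the zeros with $|a|\ge3/4$. If $|a|<3/4$, the Green function is at least $\log(4/3)$ at the origin. It is at most $\log(2/|z-a|)$, whose average over $I$ is at most $C\log(2/\ell)$.
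\end{proof}

\subsection{The conditional second moment}

For complex numbers $(c_\sigma)_{\sigma\in\Sigma_N}$, define
\begin{equation}\label{eq:V}
V_c(w):=\sum_{\sigma,\tau}c_\sigma\bar c_\tau e^{w\,\sigma\cdot\tau}
=\sum_{k\ge0}\frac{w^k}{k!}\Big|\sum_\sigma c_\sigma\sigma^{\otimes k}\Big|^2,
\end{equation}
where $|\cdot|$ is the Euclidean norm of a tensor. The Taylor coefficients are non-negative, so $|V_c(w')|\le V_c(w)$ whenever $|w'|\le w$. The function $\Pi(h,\bar h,\cdot)$ has this form.

\begin{proposition}\label{prop:second}
Let $w_1=w_1(N)$ converge to $\beta^2\kappa\e^2$. The following statements hold w.h.p.
\begin{itemize}
\item[(i)] For all $h\in S_\e$ and $0\le w\le K\e^2$,
\[
\log\Pi(h,\bar h,w)\le2N(P'+Q(h))+Nw+C\omega n .
\]
\item[(ii)] $\Av_\e\big[2N(P'+Q(h))-\log\Pi(h,\bar h,w_1)\big]_+\le C\kappa n$.
\end{itemize}
\end{proposition}

\begin{proof}
We work on the events of Propositions~\ref{prop:real} and~\ref{prop:cancel}. For real $|x|\le\e$ and complex $\theta,w$, put
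\[
f_x(\theta,w):=\Pi(x+\theta,x-\theta,w)\exp\big(-N(2P'+\chi_1x^2+\chi_0\theta^2+qw)-C_3\omega n\big).
\]
Recall that $\Re\theta^2=(\Re\theta)^2-(\Im\theta)^2$. For $C_3$ large, the two propositions give
\begin{equation}\label{eq:major}
|f_x(\theta,w)|\le1\qquad\text{if }|\theta|\le2\e,\ |w|\le K\e^2,\ \Re w\ge\beta^2(\Re\theta)^2,
\end{equation}
as well as $f_x(0,w_0)\ge e^{-C\omega n}$. Taking $\theta=iy$ in \eqref{eq:major} proves (i).

For $w=w_0$, the bound \eqref{eq:major} holds on the whole disc $|\theta|\le2\e$. By Lemma~\ref{lem:cartan},
\begin{equation}\label{eq:step1}
\frac1{2\e}\int_{-\e}^{\e}\log\frac1{|f_x(iy,w_0)|}\,\dd y\le C\omega n .
\end{equation}
Now fix $y$. The function $w\mapsto\log(1/|f_x(iy,w)|)$ is non-negative and superharmonic in the disc $|w-w_0|<w_0$. Its average there is at most its value at $w_0$. The smaller disc $|w-w_1/2|<w_1/2$ occupies a fraction at least $c\kappa^2$ of the area. It therefore contains a point $w$ with
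\[
\log\frac1{|f_x(iy,w)|}\le\frac C{\kappa^2}\log\frac1{|f_x(iy,w_0)|}.
\]
This point satisfies $|w|\le w_1$ and $\Re w\ge0$. With $h=x+iy$, we get
\[
\log\Pi(h,\bar h,w_1)\ge\log|\Pi(h,\bar h,w)|
\ge2N(P'+Q(h))-\frac C{\kappa^2}\log\frac1{|f_x(iy,w_0)|}.
\]
Part (ii) follows from \eqref{eq:step1}, because $\omega/\kappa^2=\kappa$.
\end{proof}

\subsection{From the second moment to the typical size}

\begin{lemma}\label{lem:one}
Let $g$ be a standard Gaussian variable, let $0<r\le1$, and let $A,B\in\C$ not both vanish. Put
\[
\xi:=\log|Ae^{rg}+Be^{-rg}|-\log\max(|A|,|B|).
\]
Then $\E e^{|\xi|/2}\le Cr^{-1/2}$. In particular,
\begin{equation}\label{eq:one}
\E\log|Ae^{rg}+Be^{-rg}|\ge\log|A|-\log(C/r).
\end{equation}
\end{lemma}

\begin{proof}
By symmetry, assume that $|A|=1\ge|B|$. The case $B=0$ is immediate. Otherwise, put $t_0:=\frac12\log|B|$. For real $t$,
\[
2e^{|t|}\ge|Ae^t+Be^{-t}|\ge e^t|1-e^{2(t_0-t)}|\ge ce^{-|t|}\min(1,|t-t_0|).
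\]
Thus $e^{|\xi|/2}\le Ce^{|g|/2}(1+|rg-t_0|^{-1/2})$. The expectation of this is at most $Cr^{-1/2}$, uniformly in $t_0$. Jensen's inequality gives \eqref{eq:one}.
\end{proof}

The next lemma is related to Remez-type inequalities in high dimension, such as \cite{NSV}. Analyticity alone would lose a factor of order $\log N$ in our application. We avoid this loss by using that each coordinate enters as in Lemma~\ref{lem:one}. Put $\lambda_0:=\cosh8$.

\begin{lemma}\label{lem:typical}
Let $w>0$ be smaller than a suitable absolute constant, let $g$ be a standard Gaussian vector in $\R^N$, and let
\[
\varphi(g):=\sum_\sigma c_\sigma e^{\sqrt w\,g\cdot\sigma},
\]
where the $c_\sigma\in\C$ do not all vanish. Suppose that $D\ge\max(1,Nw)$ and $V_c(\lambda_0w)\le e^DV_c(w)$. Then
\[
\E\log|\varphi(g)|\ge\tfrac12\log V_c(w)-CD\log(1/w).
\]
\end{lemma}

\begin{proof}
We have $\E|\varphi(g)|^2=e^{Nw}V_c(w)>0$. Normalise so that $V_c(w)=1$. Let $\gamma$ denote the law of $g$.

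\textit{Step 1: stability under a change of measure.} Apply Lemma~\ref{lem:one} to the $i$-th coordinate, with the others fixed. By Jensen's inequality, the increments $\Delta_i$ of the Doob martingale of $\log|\varphi(g)|$ satisfy
\[
\E\big[e^{|\Delta_i|/2}\mid g_1,\dots,g_{i-1}\big]\le Cw^{-1/2}.
\]
They are therefore conditionally subexponential with parameter $C\log(1/w)$. Hence, for $0<\theta\le c/\log(1/w)$,
\[
\log\E\exp\big(\theta(\log|\varphi|-\E\log|\varphi|)\big)\le CN\theta^2\log^2(1/w).
\]
Take $\theta=w^2$ and use the entropy inequality. For every probability measure $\pi$ with finite relative entropy $\mathcal H(\pi|\gamma)$, we obtain
\begin{equation}\label{eq:transport}
\int\log|\varphi|\,\dd\pi\le\E\log|\varphi(g)|+w^{-2}\mathcal H(\pi|\gamma)+CNw .
\end{equation}

\textit{Step 2: a set on which $\varphi$ is not small.} The Ornstein--Uhlenbeck operator with correlation $1/\sqrt3$ maps $e^{-Nw}\varphi(\sqrt3\,\cdot)$ to $\varphi$. By Gaussian hypercontractivity \cite{Gr},
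\[
\|\varphi\|_{L^4(\gamma)}^2\le e^{Nw}V_c(3w)\le e^{2D}.
\]
By the Paley--Zygmund inequality, the set $\mathcal E:=\{|\varphi|^2\ge1/2\}$ has measure $\gamma(\mathcal E)\ge\frac14e^{-4D}$.

\textit{Step 3: rotation.} Let $g'$ be an independent copy of $g$. For $t\in\C$, put $g(t):=g\cos t+g'\sin t$. Since $|\cos t|^2+|\sin t|^2=\cosh(2\Im t)$,
\[
\E|\varphi(g(t))|^2=e^{Nw}V_c\big(w\cosh(2\Im t)\big)\le e^{2D}\qquad\text{for }|t-\pi/2|\le4 .
\]
Let $\varphi^*:=\sup_{|t-\pi/2|\le\pi}|\varphi(g(t))|$. The sub-mean value inequality gives $\E(\varphi^*)^2\le Ce^{2D}$.

From now on, condition on $g'\in\mathcal E$, and write $\E'$ for the conditional expectation. By Step 2 and Jensen's inequality, $\E'\log\varphi^*\le CD$. Moreover, $\log|\varphi(g(\pi/2))|\ge-1$. Apply Lemma~\ref{lem:cartan} to $\varphi(g(t))/\varphi^*$ in the disc $|t-\pi/2|<\pi$. It gives
\[
\frac1{w^2}\int_0^{w^2}\log|\varphi(g(t))|\,\dd t\ge-1-C(1+\log\varphi^*)\log(1/w).
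\]
Hence there is a deterministic $t\in[0,w^2]$ with
\[
\E'\log|\varphi(g(t))|\ge-CD\log(1/w).
\]
The conditional law $\pi_t$ of $g(t)$ is the image of $\gamma(\cdot\mid\mathcal E)$ under the Ornstein--Uhlenbeck kernel with correlation $\sin t$. By the Gaussian logarithmic Sobolev inequality \cite{Gr}, this kernel contracts relative entropy by the factor $\sin^2t$. Thus
\[
\mathcal H(\pi_t|\gamma)\le\sin^2t\cdot\log\frac1{\gamma(\mathcal E)}\le Cw^4D .
\]
Inserting $\pi_t$ into \eqref{eq:transport} proves the lemma.
\end{proof}

\section{Proof of Theorem~\ref{thm:free}}\label{sec:free}

\begin{proof}
We return to the system at inverse temperature $\beta$. Put
\[
\Delta_N(h):=\frac1N\log|Z_N(h)|-P-Q(h).
\]

\textit{Upper bound.} Apply Proposition~\ref{prop:second}(i) with $\beta_N=\beta$ and $w=0$. It shows that w.h.p.\ $\Delta_N\le C\omega\e^2$ on $S_\e$. On the exceptional event, we use $\log|Z_N(h)|\le\log Z_N(0)+N\e$ and the fact that $N^{-1}\log Z_N(0)$ is bounded in $L^2$. Therefore
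\begin{equation}\label{eq:upper}
\limsup_{N\to\infty}\E\Av_\e(\Delta_N)_+\le C\omega\e^2 .
\end{equation}

\textit{Tying spins together.} Fix $h=x+iy\in S_\e$ with $x\ne0$. Put
\[
N_0:=\lfloor\kappa\e^2N\rfloor,\qquad N':=N-N_0,\qquad w_1:=\beta^2N_0/N .
\]
Let $Z^{[j]}$ be the part of the sum $Z_N(h)$ in which the last $j$ spins are equal. Thus $Z^{[1]}=Z_N(h)$. The total coupling between spin $N-j$ and the last $j$ spins is
\[
\xi_j:=\frac{\beta}{\sqrt{2N}}\sum_{i>N-j}(J_{i,N-j}+J_{N-j,i}).
\]
It is centred Gaussian with variance $\beta^2j/N$. We can write $Z^{[j]}=Ae^{\xi_j}+Be^{-\xi_j}$, where $(A,B)$ is independent of $\xi_j$ and $Ae^{\xi_j}=Z^{[j+1]}$. By \eqref{eq:one},
\[
\E\log|Z^{[j]}|\ge\E\log|Z^{[j+1]}|-\log\big(C\sqrt{N/j}\big),\qquad 1\le j<N_0 .
\]
Summing over $j$ yields
\begin{equation}\label{eq:tie}
\E\log|Z_N(h)|\ge\E\log|Z^{[N_0]}|-C\kappa n\log(1/\e).
\end{equation}

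Let $H'$ be the part of the Hamiltonian that involves only the first $N'$ spins. It is an SK Hamiltonian of size $N'$ at inverse temperature $\beta\sqrt{N'/N}$, which tends to $b=\beta\sqrt{1-\kappa\e^2}$. So \eqref{eq:b} holds, and $|P'-P|\le C\kappa\e^2$. Let $\Pi'$ be the function \eqref{eq:Pi} for $H'$.

The couplings between the first $N'$ spins and the tied block form a vector $\sqrt{w_1}\,g$, where $g$ is standard Gaussian and independent of $H'$. The internal energy $\Xi$ of the block is a centred Gaussian variable. Sum over the sign of the block, and substitute $\sigma\to-\sigma$ when this sign is negative. We find
\[
Z^{[N_0]}=e^{\Xi}\varphi(g),\qquad \varphi(g)=\sum_{\sigma\in\Sigma_{N'}}c_\sigma e^{\sqrt{w_1}\,g\cdot\sigma},
\]
where
\[
c_\sigma=e^{hN_0}a_\sigma+e^{-hN_0}a_{-\sigma},\qquad a_\sigma:=e^{H'(\sigma)+hM(\sigma)} .
\]
For every $k$,
\[
\sum_\sigma c_\sigma\sigma^{\otimes k}=\big(e^{hN_0}+(-1)^ke^{-hN_0}\big)\sum_\sigma a_\sigma\sigma^{\otimes k}.
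\]
The modulus of the prefactor lies between $2|\sinh(xN_0)|$ and $2\cosh(xN_0)$. By \eqref{eq:V},
\begin{equation}\label{eq:compare}
x^2\,\Pi'(h,\bar h,w)\le V_c(w)\le4e^{2\e N_0}\,\Pi'(h,\bar h,w),\qquad w\ge0 .
\end{equation}

\textit{Lower bound.} Suppose first that $H'$ satisfies the conclusions of Proposition~\ref{prop:second}. Put
\[
\Lambda(h):=2N'(P'+Q(h)),\qquad
T(h):=\big[\Lambda(h)-\log\Pi'(h,\bar h,w_1)\big]_++\log(1/x^2).
\]
Then $T\ge0$, and $\Av_\e T\le C\kappa n$ for large $N$. By \eqref{eq:compare} and Proposition~\ref{prop:second}(i),
\[
\log V_c(w_1)\ge\Lambda(h)-T(h),\qquad \log V_c(\lambda_0w_1)\le\Lambda(h)+C\kappa n .
\]
Lemma~\ref{lem:typical} therefore applies with $D=T(h)+C\kappa n$. Since $\Lambda(h)/2\ge N(P+Q(h))-C\kappa n$, it gives
\begin{equation}\label{eq:good}
\E_g\log|\varphi(g)|\ge N(P+Q(h))-C\big(T(h)+\kappa n\big)\log(1/\e).
\end{equation}

For arbitrary $H'$, apply \eqref{eq:one} to each coordinate of $g$ in turn. Let $\mathbf 1:=(1,\dots,1)$. As $c_{\mathbf 1}=2e^{H'(\mathbf 1)}\cosh(hN)$, we get
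\[
\E_g\log|\varphi(g)|\ge\log|c_{\mathbf 1}|-CN\log(1/\e)\ge-|H'(\mathbf 1)|+\log|x|-CN\log(1/\e).
\]
This shows that the expectations in \eqref{eq:tie} are finite. It also shows that the exceptional event for $H'$ costs only $o(N)$ in the lower bound for $\E\Av_\e\log|\varphi(g)|$. From \eqref{eq:tie} and \eqref{eq:good}, we conclude that
\begin{equation}\label{eq:lower}
\liminf_{N\to\infty}\E\Av_\e\Delta_N\ge-C\kappa\e^2\log(1/\e).
\end{equation}

Finally, $|\Delta_N|=2(\Delta_N)_+-\Delta_N$ and $\kappa\log(1/\e)=\e^{1/147}\log(1/\e)\le C\e^{1/150}$. The theorem follows from \eqref{eq:upper} and \eqref{eq:lower}.
\end{proof}

\section{Proof of Theorem~\ref{thm:zeros}}\label{sec:zeros}

\begin{proof}
The counting measure of the zeros is $\frac1{2\pi}\Delta\log|Z_N|$ in the sense of distributions. Moreover, $\Delta Q=\chi_1-\chi_0=q-\bar q$. The difference inside the expectation in \eqref{eq:equi} therefore equals
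\[
\frac1{2\pi\e^4}\int_{S_\e}\Big(\frac1N\log|Z_N(h)|-P-Q(h)\Big)(\Delta f)(h/\e)\,\dd x\,\dd y .
\]
Theorem~\ref{thm:free} now gives \eqref{eq:equi}.

To obtain \eqref{eq:count}, apply \eqref{eq:equi} with $2\e$ in place of $\e$. Choose smooth functions $f_-\le\mathbf 1_{\{|z|\le1/2\}}\le f_+$ with $\int(f_+-f_-)\le Cr$ and $\|\Delta f_\pm\|_\infty\le Cr^{-2}$. The left side of \eqref{eq:count} is then at most $C(r+r^{-2}\e^{1/150})$. Taking $r=\e^{1/450}$ completes the proof.
\end{proof}

\end{document}
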